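\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SK}{SK}
\DeclareMathOperator{\SUK}{SUK}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rad}{rad}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bK}{\mathbf K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
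\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\hF}{\widehat F}

\title{Unitary Whitehead groups and surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the unitary form of Suslin's conjecture on reduced Whitehead groups for function fields of surfaces over finite fields, using Suslin homology, the $K$-theory of orders, and patching of hermitian forms. More precisely, over such a field the reduced unitary Whitehead group vanishes for every division algebra of degree prime to the characteristic. Together with the linear case, which we prove along the way, this solves the Kneser--Tits problem for the corresponding groups of type $A$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about reduced unitary Whitehead groups, that is, the groups
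\[
\SUK_1(D)=\Sigma'(D)/\Sigma(D).
\]
Here $D$ is a division algebra with center $L$ and with an involution of the second kind whose fixed field in $L$ is $F$. The group $\Sigma(D)$ is generated by the nonzero symmetric elements, and $\Sigma'(D)$ consists of the elements with reduced norm in $F^*$. Together with $\SK_1(D)=\ker(\Nrd\colon K_1(D)\to L^*)$, these groups govern the Kneser--Tits problem and $R$-equivalence for simply connected groups of type $A$ (\cite{CM,Gille}). Both vanish over global fields (\cite{PY,Wang}), and both can be nonzero in cohomological dimension $4$ (\cite{Platonov,Yan78}).

A conjecture going back to Suslin (\cite{Suslin}) predicts that they vanish in cohomological dimension $3$; see \cite{Pei} for the formulation that includes the unitary case. Under suitable assumptions on the characteristic, the known cases include
\begin{itemize}
\item algebras of square-free degree, and fields of cohomological dimension at most $2$ (\cite{GB,Wang,Yan74}),
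\item algebras of degree $4$, by work of Rost and Merkurjev (\cite{KMRT,Mer99,Mer00}),
\item complete discretely valued fields, and for $\SK_1$ more general henselian fields (\cite{HT,Soman,Yan78}), and
\item over function fields of $p$-adic curves, $\SK_1$ in prime period when there are enough roots of unity (\cite{Bhaskhar}), and $\SUK_1$ in period $2$ (\cite{Pei}).
\end{itemize}

\noindent In Theorem \ref{thm_main} we prove the conjecture over function fields of surfaces over finite fields, for algebras of any degree prime to the characteristic. The global input is a descent property of Suslin homology over a finite field. It rests on Kerz and Saito's proof of Kato's conjecture (\cite{KerzSaito}), in the form given by Kelly and Saito (\cite{KellySaito}), and it applies to elements that are congruent to $1$ along the ramification of the algebra. We reduce to such elements by a gluing argument. In the unitary case this uses the patching of Harbater, Hartmann and Krashen (\cite{HHK}) and a theorem of Parimala, Preeti and Suresh on reduced norms (\cite{PPS}). Patching was applied to Whitehead groups in \cite{Bhaskhar,Pei}, and spaces of curves were used to study one-cycles over finite fields by Koll\'ar and Tian in \cite{KT}.

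\section{Preliminaries}
In all that follows, $k$ is a finite field of characteristic $p$, and central simple algebras have degree prime to $p$. A \emph{surface field} is a finitely generated extension of $k$ of transcendence degree $2$. A \emph{model} of it is a smooth projective surface over $k$ with that function field.

\subsection{Models and valuations}\label{sub_models}
Let $F$ be a surface field. The valuation rings of $F$ centered on a closed subset of a model form a quasi-compact space, in which the conditions $f\in\cO$ are open. Any finitely many elements of $F$ become morphisms to $\bP^1$ on a suitable blow-up. If such an element belongs to a valuation ring, it is then regular at the center. We call the combination of these facts \emph{compactness}.

By Abhyankar's inequality, a rank one valuation $w$ of $F$ is of one of three types:
\begin{enumerate}[(i)]
\item divisorial, with a global residue field;
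\item with value group isomorphic to $\bZ^2$ and finite residue field;
\item of rational rank one, with residue field algebraic over $k$.
\end{enumerate}
We write $F_w$ for the completion.

\begin{lemma}\label{lemma_local}
Let $E$ be one of the fields $F_w$, or a complete discretely valued field whose residue field is a local field of characteristic $p$. Then $\SK_1(A)=0$ for every central simple $E$-algebra $A$.
\end{lemma}
\begin{proof}
We may assume that the degree is a power of a prime $\ell$. In type (iii), $E$ has $\ell$-cohomological dimension at most $2$, and \cite[Thm. 1.1]{GB} applies. In the other cases $E$ is henselian of $\ell$-cohomological dimension $3$, and its value group has $\ell$-rank $1$ or $2$. These cases are covered by \cite[Thm. 1.1]{Soman}.
\end{proof}

\begin{definition}
Let $\alpha\in\Br(F)$ have order prime to $p$. A valuation of $F$ is \emph{split} if $\alpha$ vanishes over its henselization. A polynomial with coefficients in $F$ is \emph{$\alpha$-unipotent} if it is congruent to $1$ modulo $\fm_w$ for every divisorial valuation $w$ at which $\alpha$ ramifies, and for at least one divisorial valuation.
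\end{definition}

\begin{lemma}\label{lemma_affine}
Every model $S$ has a nonempty affine open subset $S^\circ$ containing the centers of all non-split valuations. If $\alpha$ is unramified on $S$, any nonempty affine open subset will do.
\end{lemma}
\begin{proof}
Let $\Gamma\subset S$ be the reduced ramification curve. Call a closed point $P$ split if $\alpha$ vanishes over the fraction field of $\cO_{S,P}^h$. Points outside $\Gamma$ are split, by purity and because $\Br(k(P))=0$. By Chebotarev's theorem, each component of $\Gamma$ contains a regular point $P_i$ of $\Gamma$ that decomposes completely in the cyclic extension defined by the residue of $\alpha$. The points $P_i$ are split for the same reasons.

Let $\mathcal L$ be ample on $S$. Choose $m,m_i>0$ such that $\mathcal L^m|_\Gamma(-\sum m_iP_i)$ has degree $0$ on every component. This bundle has finite order, since $k$ is finite. After passing to multiples, it is trivial and $H^1(S,\mathcal L^m(-\Gamma))=0$. Hence there is an ample curve that meets $\Gamma$ only in the $P_i$. Let $S^\circ$ be its complement.

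All closed points outside $S^\circ$ are split, and so are the valuations centered at them. Along a curve $Z\subset S\setminus S^\circ$, the class $\alpha$ is unramified. Its image in $\Br(k(Z))$ is everywhere locally trivial, because the rank two valuations refining $Z$ are split. So this image is zero, and the valuation of $Z$ is split too.
\end{proof}

\subsection{Hermitian matrices}
In this subsection $p$ is odd, $F$ is an infinite field containing $k$, and $L$ is an \'etale quadratic $F$-algebra. Let $A$ be an Azumaya $L$-algebra whose degree $n\ge2$ is a power of $2$, with an $L/F$-involution $\tau$. We write $g^\dagger$ for the conjugate transpose of a matrix over $A$.

\begin{definition}
Let $\cN(F)\subset F^*$ be the group of reduced norms of invertible hermitian matrices over $A$, of all sizes. For two such matrices, write $s\approx s'$ if $s'=g^\dagger sg$ with $\Nrd g=1$. Let $\cV(F)$ be the set of invertible hermitian matrices of even size, modulo $\approx$ and addition of blocks $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
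\end{definition}

Elementary operations show that $s\oplus(-s^{-1})\approx J\oplus\dots\oplus J$. So $\cV(F)$ is an abelian group under $\oplus$, with a homomorphism $\Nrd\colon\cV(F)\to F^*$. We call a matrix \emph{basic} if it has the form
\[
ha\oplus hb\oplus(-hab)^{-1}\oplus(-h)^{-1},
\]
where $h$ is invertible and hermitian, and $a,b$ are invertible elements of $F[\theta]$ for a matrix $\theta$ with $h\theta$ hermitian. Basic matrices have reduced norm $1$.

\begin{lemma}\label{lemma_hermitian}
Suppose that $F$ is henselian, with finite residue field and value group isomorphic to $\bZ^2$. Then the kernel of $\Nrd\colon\cV(F)\to F^*$ is generated by basic matrices. If $L$ is a field, this map is surjective.
\end{lemma}
\begin{proof}
If $L=F\times F$, then $A=B\times B^{\mathrm{op}}$, and any two invertible hermitian matrices with the same size and the same reduced norm are equivalent. So let $L$ be a field, and write $A=M_e(D)$ with $D$ a division algebra. We are free to choose an $L/F$-involution on $D$, again denoted by $\tau$. Hermitian matrices of size $r$ over $A$ then correspond to those of size $re$ over $D$, compatibly with $\oplus$ and $\approx$. Each of the latter is equivalent to a diagonal matrix, whose entries may be reordered.

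Let $\overline\cV$ be the quotient of $\cV(F)$ by the basic classes. For symmetric $d\in D^*$, let $[d]\in\overline\cV$ be the difference of the classes of $\langle d\rangle\oplus s$ and $\langle1\rangle\oplus s$, for any $s$ of suitable size. These elements generate $\overline\cV$, and $\Nrd[d]=\Nrd d$. The basic matrices give
\begin{equation}\label{eq_R1}
[dd']=[d]+[d']\quad\text{if $d,d'\in F[\theta]$ for a symmetric $\theta\in D$.}
\end{equation}
If $\Nrd g=\Nrd g'$, then $\langle\tau(g)dg,1\rangle\approx\langle d,\tau(g')g'\rangle$. Hence $\nu(g)=[\tau(g)g]$ is a homomorphism on $D^*$ that depends only on $\Nrd g$, and
\begin{equation}\label{eq_R2}
[\tau(g)dg]=[d]+\nu(g).
\end{equation}
If $D=L$, the lemma follows from \eqref{eq_R1}. We assume from now on that $D\ne L$.

Choose $a,b\in F$ whose values are a basis of the value group, with $L=F(\xi)$ and $\xi^2=a$ if $L/F$ is ramified. Put $a'=a$ in the unramified case and $a'=\xi$ in the ramified case. By the structure of the tame Brauer group (\cite[Ch. 7]{TW}), we can write uniquely
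\[
[D]=(\chi_1,a')+(\chi_2,b)+(a',b)_\zeta .
\]
Here the $\chi_i$ are unramified characters, $\zeta\in L$ is a root of unity of $2$-power order, and the last term is the symbol algebra whose degree is that order. The corestriction of $[D]$ is zero.

In the unramified case, $\tau[D]=-[D]$ gives $\tau\zeta=\zeta^{-1}$. Then $(a,b)_\zeta$ has an $L/F$-involution fixing its standard generators, so its corestriction is zero. Corestriction is injective on unramified characters, so $\chi_1=\chi_2=0$. In the ramified case, the projection formula gives $(\chi_1,-a)+(2\chi_2,b)+(-a,b)_\zeta=0$ over $F$. Hence $\chi_1=2\chi_2=0$ and $\zeta=1$.

We may therefore assume that $D$ is generated over $L$ by symmetric elements $x,y$, as in one of the following cases. In each we also define symmetric elements $z_1,z_2,z_3$, and $m$ denotes the degree of $D$.
\begin{enumerate}[(a)]
\item $L/F$ is unramified, $x^m=a$, $y^m=b$, and $xy=\zeta yx$. Take $z_1=x$, $z_2=y$, $z_3=cxy$, where $c\in L$ is a unit with $\tau(c)=\zeta c$. Since $\tau(c^{m/2})=-c^{m/2}$, the unit $c^m$ is a nonsquare in $F$.
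\item $L/F$ is ramified, $m=2$, $x^2$ is a nonsquare unit of $F$, $y^2=b$, and $xy=-yx$. Take for $z_1$ a unit of $F(x)$ with nonsquare norm, and $z_2=y$, $z_3=\xi xy$.
\end{enumerate}
In both cases the elements $\Nrd z_i$ form a basis of $F^*/F^{*2}$. The image of $\Nrd$ also contains $F^{*m}$, so it is all of $F^*$.

We claim that every symmetric $d\in D^*$ has the form $\tau(g)zg$ with $z\in\{1,z_1,z_2,z_3\}$. In case (a), the values of these four elements represent the value group of $D$ modulo $2$. If $d$ and $z$ have the same value, the residue of $z^{-1}d$ lies in the residue field of $F$, and so is a norm from that of $L$. In case (b), no symmetric element has the value of $\xi$. In value $0$ the residues are taken modulo squares, which gives $1$ and $z_1$. In the values of $z_2$ and $z_3$ we argue as in (a), with norms from $F(x)$. So in all cases we reduce to $d=z(1+\varepsilon)$ with $\varepsilon$ of positive value, and then $g=(1+\varepsilon)^{1/2}\in F[\varepsilon]$ proves the claim.

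Since $2[z]=\nu(z)$, the group $\overline\cV/\nu(D^*)$ is killed by $2$ and generated by the $[z_i]$. The group $D^*$ is generated by $L^*$, $F(x)^*$, $y$ and the $1$-units, so $\Nrd\nu(g)=N_{L/F}(\Nrd g)$ is always a square. An element of the kernel of $\Nrd$ on $\overline\cV$ is therefore of the form $\nu(g)$ with $N_{L/F}(\Nrd g)=1$. In particular, $g$ is a unit.

Put $y'=y^{m/2}$. As $y'^2\in F$, the relations \eqref{eq_R1} and \eqref{eq_R2} give $[y'dy'^{-1}]=[d]$. Taking $d=x$ shows that $[-1]=0$. In case (a), $\Nrd g=l^m$ with $l\in L$. Then $N_{L/F}(l)$ is a power of $\zeta$ lying in $F$, so $\nu(g)=\nu(l)=[\pm1]=0$. In case (b), $\Nrd g=\Nrd(dl)$ with $d\in F(x)$ and with $l\in L$ a $1$-unit of norm $1$. Then $d^2$ has norm $1$ in $F(x)/F$, so $d^2=yvy^{-1}/v$ for some $v\in F(x)^*$. Thus $\nu(g)=[d^2]=0$.
\end{proof}

\begin{corollary}\label{cor_local}
If $F$ is a surface field and $w$ has rank one, then every element of $F_w^*$ that is a reduced norm from $A\otimes_FF_w$ lies in $\cN(F_w)$.
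\end{corollary}
\begin{proof}
This is clear if $L\otimes_FF_w$ is not a field. Otherwise, type (ii) is Lemma \ref{lemma_hermitian}. For types (i) and (iii) we use that $\SUK_1$ of a tame algebra of $2$-power degree vanishes over fields of $2$-cohomological dimension at most $2$, and over complete discretely valued fields with such a residue field (\cite{GB,Yan74,Yan78}; see \cite[Rem. 3.2, Thm. 3.6]{HT}).
\end{proof}

\subsection{Suslin homology and divisors on simplices}
For a smooth separated $k$-scheme $Y$ of finite type, let $C_*(Y)$ be its Suslin complex. Thus $C_j(Y)$ is free on the integral closed subschemes of $\Delta^j\times Y$ that are finite and surjective over $\Delta^j$. Let $n$ be prime to $p$.

\begin{lemma}\label{lemma_descent}
Let $Y'\to Y$ be a smooth surjection of such schemes, with \v Cech nerve $Y'_\bullet$. Suppose that $Y$ is connected and that the generic fiber has a geometrically connected component. Then $\operatorname{Tot}C_*(Y'_\bullet)/n\to C_*(Y)/n$ is a quasi-isomorphism.
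\end{lemma}
\begin{proof}
By the main theorem of \cite{KellySaito}, a geometric effective motive $M$ over $k$ with coefficients in $\bZ/n$ has a functorial exact sequence
\[
H^W_{i+2}(M)\to H_i(M)\to H_i^{\text{\'et}}(M).
\]
For the motive of a smooth scheme $X$, the middle term is Suslin homology and the right term is dual to $H^{i+1}_{\text{\'et}}(X,\bZ/n)$. The weight homology $H^W_*$ is then $(\bZ/n)^{\pi_0(X)}$, placed in degree $0$.

We apply this to the complex $M_N=[Y'_N\to\dots\to Y'_0\to Y]$. For fixed $i$ and large $N$, the right term vanishes by cohomological descent. The weight homology is computed by the augmented simplicial set $\pi_0(Y'_\bullet)$, whose components can be read off from the generic fibers over $Y$. Taking the product with the given geometrically connected component is an extra degeneracy. So the left term vanishes for large $N$ as well, and the lemma follows.
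\end{proof}

\begin{lemma}\label{lemma_sections}
Let $C$ be a projective scheme of pure dimension $1$ over a field, and let $X\to C$ be a Severi--Brauer scheme of relative dimension $n-1\ge1$. The scheme of sections $\sigma$ with $H^1(C,\sigma^*T_{X/C})=0$ has a geometrically connected component.
\end{lemma}
\begin{proof}
Over the algebraic closure, the Brauer group of $C$ vanishes. So $X$ becomes the bundle of lines in a vector bundle $\cE$, and sections are line subbundles $M\subset\cE$. On a reduced irreducible component $C_i$, the degree of $\sigma^*T_{X/C}$ is $\deg\cE|_{C_i}-n\deg M|_{C_i}$. Its class modulo $n$ depends only on $X|_{C_i}$, so it is constant on Galois orbits of components. We can therefore fix a multidegree of $M$ for which the vector of these degrees is Galois invariant.

Twisting $M$ by a negative power of an ample bundle on $C$ preserves this invariance. So we can arrange that $\cE\otimes M^{-1}$ is globally generated and has vanishing $H^1$ for all $M$ of the chosen multidegree. The corresponding sections form an open and closed subscheme defined over the ground field. Geometrically it is an open substack of a vector bundle over a connected component of the smooth Picard stack of $C$. It is nonempty because $n\ge2$, and hence it is irreducible.
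\end{proof}

Now let $F$ be a surface field, let $L$ be either $F$ or a separable quadratic extension of $F$, and let $A$ be a central simple $L$-algebra of degree $n\ge2$ and class $\alpha$. If $L\ne F$, we assume that $A$ is as in the previous subsection. For a field $E\supset F$, let $i(E)$ be the common index of the simple factors of $A\otimes_FE$. We write $T_0,\dots,T_q$ for the barycentric coordinates on $\Delta^q$.

\begin{definition}
Let $z_*$ be Bloch's complex in codimension one: $z_q$ is the group of divisors on $\Delta^q_F$ that avoid the vertices. Let $z^A_q\subset z_q$ be generated by the cycles $i(F(W))\cdot W$, for $W$ prime.
\end{definition}

For $L=F$ this is the twisted cycle complex of \cite{KL}. In that case $z^A_q$ is generated by $1/n$ times the cycles of coherent $A\otimes\cO$-modules that are torsion-free on a prime divisor. Restricting such modules to faces shows that $z^A_*$ is a subcomplex. It contains the divisor of every reduced norm from $A\otimes F(\Delta^q)$ that is a unit at the vertices. For $L\neq F$, the group $z^A_*$ is the preimage of the corresponding subcomplex over $L$. In both cases $n$ kills $z_*/z^A_*$.

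The next lemma is the usual reciprocity argument (cf. \cite{KL,MS,NS}).

\begin{lemma}\label{lemma_reciprocity}
\begin{enumerate}[\upshape(1)]
\item Suppose that $L=F$. There is a homomorphism $\rho\colon z^A_1\to K_1(A)$ that vanishes on $\partial z^A_2$ and sends $\dv\Nrd(T_0+T_1y)$ to the class of $y$, for every $y\in\GL_r(A)$.
\item Suppose that $L\ne F$. If $\lambda\in F^*$ and $\dv(T_0+T_1\lambda)\in z^A_1+\partial z_2$, then $\lambda\in\cN(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\vartheta=-T_0/T_1$. To a finite length $A\otimes\cO$-module on $\Delta^1_F$ supported away from the vertices, attach the class of its automorphism $\vartheta$. By d\'evissage this defines $\rho$. On the cokernel of $T_0+T_1y$, the element $\vartheta$ acts as $y$ with its generalized $1$-eigenspace removed. This gives the stated value.

Let $W\subset\Delta^2_F$ be a prime divisor avoiding the vertices, and let $M$ be a simple $A\otimes F(W)$-module. Consider the element
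\[
[M]\cdot\{-T_0/T_2,-T_1/T_2\}\in K_2(A\otimes F(W)).
\]
The transfers of its boundaries at the closed points of the regular projective model of $W$ have sum zero in $K_1(A)$. The tame symbol is trivial at the points at infinity, because $T_0+T_1+T_2=1$. The remaining points contribute $\pm\rho\,\partial(i(F(W))\cdot W)$. This proves (1).

For (2), apply (1) to the split algebra. It shows that $\lambda$ is a product of elements $N_{E/F}(c)^{i(E)}$, with $E/F$ finite and $c\in E^*$. There is a nondegenerate hermitian module over $A\otimes_FE$ of reduced dimension $i(E)$. Composing its form with a nonzero $F$-linear map $E\to F$ gives a nondegenerate hermitian form over $A$. Multiplication by $c$ is self-adjoint for this form and has reduced norm $N_{E/F}(c)^{i(E)}$. After adding a summand to make the module free, this element is a quotient of reduced norms of two hermitian matrices.
\end{proof}

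\begin{proposition}\label{prop_unipotent}
Let $q\in\{1,2\}$, and let $H\in F[T_1,\dots,T_q]=\cO(\Delta^q_F)$ be $\alpha$-unipotent as a polynomial over $L$. If $q=2$, assume that $L=F$ and that the restriction of $H$ to each edge is a reduced norm over the function field of that edge. Then $\dv H\in z^A_q+\partial z_{q+1}$.
\end{proposition}
\begin{proof}
Put $B=\Delta^q_k$. Choose a model $S$ of $L$ on which the coefficients of $H$ are morphisms to $\bP^1$, and let $\Gamma$ be the ramification curve of $\alpha$. The coefficients of $H-1$ vanish along $\Gamma$, so their poles are bounded by an effective divisor $Z$ disjoint from $\Gamma$. View $H$ as a section of $\cO(Z)$ on $S\times B$, and let $\cC$ be its zero scheme. Then $\cC$ is disjoint from $\Gamma\times B$. Since $H\equiv1$ at some divisorial valuation, $H$ does not vanish on any component of a geometric fiber of $S\times B\to B$. So $\cC\to B$ is a flat projective family of curves, possibly empty.

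By purity, $\alpha$ is represented on $S\setminus\Gamma$ by a Severi--Brauer scheme $X$ of relative dimension $n-1$. Consider the sections of $X$ over the fibers of $\cC\to B$ that satisfy the vanishing condition of Lemma \ref{lemma_sections}. They form a smooth $B$-scheme, and each of its fibers has a geometrically connected component. Choose a quasi-compact open subscheme $B'$ that surjects onto $B$ and meets such a component over the generic point of each face of $B$, including $B$ itself. The class $\alpha$ vanishes on $\cC\times_BB'$.

For a generator $W$ of $C_j(B)$, let $\varphi(W)$ be the divisor of the norm of $H$ along $W_F\to\Delta^j_F$. It avoids the vertices, because $H(b)$ is a unit of $F\otimes_kk(b)$ for every closed point $b\in B$. Since $\mathbb G_m$ is a presheaf with transfers, $\varphi\colon C_*(B)\to z_*$ is a map of complexes.

The map $\varphi$ sends the image of $C_*(B')$ into $z^A_*$. Indeed, if $W$ maps to $B'$, then every component of the divisor of $H$ on $W_F$ has a function field $E$ with $i(E)=1$, so its pushforward lies in $z^A_*$. The map $\varphi$ also sends $C_*(\Phi)$ into $z^A_*$ for every proper face $\Phi$. If $W$ maps to a closed point of $B$, then $\varphi(W)=0$. If $W$ dominates an edge of $\Delta^2$, then $\varphi(W)$ is the divisor of a reduced norm.

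For $Y$ smooth over $B$, let $\overline C_*(Y)$ be the quotient of $C_*(Y)/n$ by the subcomplexes $C_*(Y\times_B\Phi)/n$, for $\Phi$ a proper face. It has the usual finite resolution by these complexes, indexed by all faces. Applying Lemma \ref{lemma_descent} over each face, we find that
\[
\operatorname{Tot}\overline C_*(B'_\bullet)\to\overline C_*(B)
\]
is a quasi-isomorphism. Its composite with $\varphi\colon\overline C_*(B)\to z_*/z^A_*$ is zero, so the latter map is zero on homology. The identity of $\Delta^q$ is a cycle of $\overline C_q(B)$, and its image is $\dv H$.
\end{proof}

\subsection{Orders and $K$-theory}
In this subsection we fix a prime $\ell\ne p$. All $K$-groups and nonconnective $K$-theory spectra are localized at $\ell$. On $k$-algebras, $K$-theory then satisfies excision and is insensitive to nilpotent ideals (\cite{Weibel}). We also use localization sequences and Zariski descent (\cite{TT,WY}).

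A \emph{symbol} in $K_2(A)$, for a central simple algebra $A$, will mean a class $\{a,b\}$ where $a$ and $b$ are units of an \'etale subalgebra of some $M_r(A)$.

\begin{lemma}\label{lemma_symbols}
Let $\cO$ be a semilocal principal ideal domain containing $k$, whose residue fields at maximal ideals are finite or global. Let $A$ be a central simple algebra of $\ell$-power index over its fraction field, let $\Lambda$ be a maximal order, and put $\overline\Lambda=\Lambda/\rad\Lambda$. Then the kernel of the composite
\[
\epsilon\colon K_1(\overline\Lambda)\to K_1(\Lambda)\to K_1(\overline\Lambda)
\]
of transfer and reduction is generated by boundaries of symbols.
\end{lemma}
\begin{proof}
The map $\epsilon$ is the product of the corresponding maps for the completions. Consider one completion $\kappa[[t]]$. Over $\kappa((t))$, the algebra $A$ is Brauer equivalent to $D_0\otimes(E/\kappa,\sigma,t)$, where $D_0$ is a division algebra over $\kappa$ and $E/\kappa$ is cyclic of $\ell$-power degree. The completed order is Morita equivalent to $(D_0\otimes E)[[\pi;\sigma]]$, with $\pi^{[E:\kappa]}=t$.

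The reduced norm identifies $K_1(D_0\otimes E)$ with $E^*$, and $\epsilon$ becomes $1-\sigma^{\pm1}$. Its kernel is $\kappa^*=\Nrd(D_0^*)$. So it is generated by classes of elements $d\in D_0^*$. As $p$ is inverted, we may take $d$ separable over $\kappa$. Then $\{\pi,d\}$ is a symbol, and its boundary is $\pm[d]$ because $\pi$ commutes with $D_0$.

It remains to approximate this symbol, together with the trivial symbol at the other completions. Place the entries in maximal \'etale subalgebras of the completions of some $M_r(A)$. By weak approximation and the implicit function theorem, $M_r(A)$ has an \'etale subalgebra whose completions are conjugate to these. Choose elements in it that agree with the given entries up to $1$-units. This changes each local symbol by an element divisible by all powers of $\ell$. The boundary is unchanged, since $E^*\otimes\bZ_{(\ell)}$ has no nonzero element with that property.
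\end{proof}

\begin{proposition}\label{prop_moving}
Let $A$ be a central simple algebra of $\ell$-power degree and class $\alpha$ over a surface field, and let $x\in\SK_1(A)$. Then some prime-to-$\ell$ multiple of $x$ is represented by a matrix $y$ for which $\Nrd(1+T(y-1))$ is $\alpha$-unipotent.
\end{proposition}
\begin{proof}
On some model, choose a locally free order $\Lambda_0$ in $A$ that is Azumaya outside a nonzero effective divisor, with ideal $I$. Represent $x$ in $\GL_2(A)$. Let $\cO$ be a valuation ring centered on $V(I)$, and let $w$ be its rank one coarsening. By Lemma \ref{lemma_local}, $x$ is a product of elementary matrices over the completion at $w$. Approximating them, we find a representative of $x$ in $1+IM_2(\Lambda_0\cO)$.

By compactness, there is a blow-up $S$ with the following property. If $\Lambda$ is a maximal order on $S$ containing the pullback of $\Lambda_0$, then $x$ has a representative
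\[
x_P\in1+IM_2(\Lambda_P)
\]
for every closed point $P$ of $V(I)\subset S$. The order $\Lambda$ is locally free, and Azumaya outside $V(I)$. Choose $S^\circ$ as in Lemma \ref{lemma_affine}, meeting $V(I)$, and let $R$ be the localization of $\cO(S^\circ)$ at $1+I$. We write $[1/I]$ for restriction to the complement of $V(I)$. Then $R[1/I]$ is a Dedekind domain, whose maximal ideals correspond to curves $Z\subset S^\circ$ meeting $V(I)$ properly.

For a localization $R'$ of $R$, let $\cT(R')$ be the cofiber of $\bK(\Lambda_{R'},I)\to\bK(\Lambda_{R'}[1/I])$. There is also a fiber sequence
\begin{equation}\label{eq_T}
\bK(\Lambda_{R'}\text{ on }V(I))\to\bK(\Lambda_{R'}/I)\to\cT(R').
\end{equation}
So $\cT$ satisfies Zariski descent, commutes with filtered colimits, and is supported on the curve $V(I)$. Let $R_\eta$ be the semilocalization of $R$ at the generic points of $V(I)$. For a closed point $P\in V(I)\cap S^\circ$, let $R_{P,\eta}$ be the semilocalization at those generic points which specialize to $P$, and let $\cT_P$ be the fiber of $\cT(R_P)\to\cT(R_{P,\eta})$. We obtain a map of fiber sequences
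\[
\begin{tikzcd}
\bigoplus_Z\bK(\Lambda\otimes k(Z))\arrow[r]\arrow[d,"\delta=(\delta_P)"]&\bK(\Lambda_R[1/I])\arrow[r]\arrow[d]&\bK(A)\arrow[d]\\
\bigoplus_P\cT_P\arrow[r]&\cT(R)\arrow[r]&\cT(R_\eta),
\end{tikzcd}
\]
and a compatible one for each $R_P$.

\emph{Claim 1. The group $\pi_2\cT(R_{P,\eta})$ is generated by the images of $K_2(A)$ and $\pi_2\cT(R_P)$.}
Write $\Lambda'=\Lambda\otimes R_{P,\eta}$ and $\overline\Lambda=\Lambda'/\rad\Lambda'$. By d\'evissage and nil-invariance, \eqref{eq_T} gives an exact sequence
\[
K_2(\overline\Lambda)\to\pi_2\cT(R_{P,\eta})\to\ker\epsilon\to0 .
\]
By Lemma \ref{lemma_symbols}, only the image of $K_2(\overline\Lambda)$ remains to be treated.

The ring $\overline\Lambda$ is a product of simple algebras over global fields, whose centers are separable over the residue fields of $R_{P,\eta}$. The image $\fM_0$ of $\Lambda_P$ in $\overline\Lambda$ is the quotient of $\Lambda_P/I$ by a nilpotent ideal, and it has finite index in a maximal order $\fM$. Choose an ideal $\mathfrak c\subset\fM_0$ of $\fM$ of finite index. Since $\fM/\mathfrak c$ is finite, $K_2(\fM/\mathfrak c)=0$. Excision then shows that $K_2(\Lambda_P/I)\to K_2(\fM)$ is surjective. So $K_2(\fM)$ maps into the image of $\pi_2\cT(R_P)$.

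By the localization sequence and Lemma \ref{lemma_symbols}, applied to the factors of $\fM$, the group $K_2(\overline\Lambda)$ is generated by $K_2(\fM)$ and symbols. The entries of a symbol are polynomials in a single matrix $\overline\theta$, with coefficients in a residue field of $R_{P,\eta}$. Lift $\overline\theta$ to a matrix over $\Lambda'$, and lift the two polynomials so that they reduce to $1$ at the other maximal ideals. We get two commuting invertible matrices over $\Lambda'$. So the symbol lifts to $K_2(\Lambda')$, and its image comes from $K_2(A)$. This proves the claim.

\emph{Claim 2. On $\pi_1$, the image of $\delta$ is the direct sum of the images of the $\delta_P$.}
Let $Z$ pass through $P$, with local equation $f$. The spectrum $\cT_P$ is the fiber of $\cT(R_P)\to\cT(R_P[1/f])$. Since $f$ and a generator of $I$ form a regular sequence on $\Lambda_P$, the transfer from $\bK(\Lambda_P/f,I)$ factors through the fiber of $\bK(\Lambda_P,I)\to\bK(\Lambda_P[1/f],I)$. This fiber maps trivially to $\cT_P$. So $\delta_P$ kills the classes of elements of $1+I(\Lambda_P/f)$. These include all units of $\Lambda\otimes k(Z)$ that are close to $1$ at the places of $k(Z)$ over $P$. The claim follows by weak approximation at the finitely many places over $Z\cap V(I)$.

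We can now conclude. Since $\Nrd x=1$, the boundaries of $x$ in the groups $K_0(\Lambda\otimes k(Z))$ vanish. So $x$ lifts to $\widetilde x\in K_1(\Lambda_R[1/I])$. The representatives $x_P$ show that $x$ maps to zero in $\pi_1\cT(R_\eta)$. Hence the image of $\widetilde x$ in $\pi_1\cT(R)$ comes from a family $(\xi_P)\in\bigoplus\pi_1\cT_P$.

For each $P$, the class $\widetilde x-x_P\in K_1(\Lambda_P[1/I])$ comes from some $g\in\bigoplus_{Z\ni P}K_1(\Lambda\otimes k(Z))$, and $x_P$ maps to zero in $\pi_1\cT(R_P)$. So $\xi_P-\delta_P(g)$ is a boundary from $\pi_2\cT(R_{P,\eta})$. By Claim 1, $\xi_P$ lies in the image of $\delta_P$. By Claim 2, we can change the lift $\widetilde x$ so that it maps to zero in $\pi_1\cT(R)$. It then comes from $K_1(\Lambda_R,I)$.

A prime-to-$\ell$ multiple of $x$ is therefore represented by some $y\in\GL_r(\Lambda_R)$ with $y\equiv1\bmod I$, and $\Nrd(1+T(y-1))\in1+IR[T]$. Every divisorial valuation at which $\alpha$ ramifies is centered on $V(I)\cap S^\circ$, and this curve is nonempty.
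\end{proof}

\section{Proof of the main result}
We are now ready for the main theorem.

\begin{theorem}\label{thm_main}
Let $F$ be the function field of a surface over a finite field of characteristic $p$, let $L/F$ be a separable quadratic extension, and let $D$ be a central division $L$-algebra of degree prime to $p$ with an $L/F$-involution $\tau$. Then
\[
\SUK_1(D)=0 .
\]
In other words, every element of $D^*$ with reduced norm in $F$ is a product of symmetric elements. Moreover, $\SK_1(A)=0$ for every central simple algebra $A$ of degree prime to $p$ over such a function field.
\end{theorem}

\begin{remark}
Let $G$ be a simply connected absolutely almost simple $F$-group of type $A$, inner or outer, whose underlying division algebra has degree prime to $p$. The group $G(F)/R$ is isomorphic to $\SK_1$ or $\SUK_1$ of that algebra, and so is the Whitehead group of $G$ when $G$ is isotropic (\cite{CM,Gille}). Hence $G(F)/R$ is trivial. If $G$ is isotropic, then $G(F)$ is generated by the rational points of the unipotent radicals of its parabolic subgroups, and it is simple modulo its center.
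\end{remark}

We first recall what we need from patching. Let $\hF$ be the function field of a regular connected projective flat curve over $k[[t]]$, whose reduced closed fiber has normal crossings. Choose a finite set of closed points $P$ that contains the crossings and meets every component. Let $U$ run through the components of its complement in the closed fiber. To these are attached complete rings $\widehat R_P$, $\widehat R_U$ with fraction fields $\hF_P$, $\hF_U$. To each branch $\wp$ of $U$ at $P$ is attached a field $\hF_\wp$ containing $\hF_P$ and $\hF_U$. It is complete and discretely valued, its residue field is a local field, and $\hF_P$ is dense in the product of the $\hF_\wp$ over the branches at $P$. We use three facts.
\begin{enumerate}[(P1)]
\item The field $\hF$ is the inverse limit of the fields $\hF_P$, $\hF_U$, $\hF_\wp$. If $G$ is a linear algebraic group with $H^1(\hF,G)=1$, then every family $g_\wp\in G(\hF_\wp)$ has the form $g_Ug_P^{-1}$ (\cite[\S3, in particular Cor. 3.6]{HHK}).
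\item The completion of $\hF$ at any discrete valuation contains some $\hF_P$ or $\hF_U$ (\cite[Prop. 7.4]{HHK}).
\item Over the function field of a curve over a nonarchimedean local field, consider a central simple algebra of degree prime to the residue characteristic. An element that is a reduced norm over the completion at every discrete valuation is a reduced norm (\cite[\S11]{PPS}; see also \cite{PS}).
\end{enumerate}

\begin{proof}
Both groups decompose according to the primary components of the algebra (\cite{Yan78}). So we assume that the degree $n>1$ is a power of a prime $\ell\ne p$. We treat $\SK_1$ first, and then pass to the unitary case in several steps.

\emph{Step 1.} We show that $\SK_1(A)=0$. By Proposition \ref{prop_moving}, it is enough to consider the class of a matrix $y$ with $\Nrd y=1$ for which $Q(T)=\Nrd(1+T(y-1))$ is $\alpha$-unipotent. As $Q(0)=Q(1)=1$, we can write $Q=1+T(1-T)Q_1(T)$. The polynomial
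\[
H=1+T_0T_1Q_1(T_1)
\]
on $\Delta^2$ is $\alpha$-unipotent. It restricts to $1$ on two edges and to $\Nrd(T_0+T_1y)$ on the third. By Proposition \ref{prop_unipotent},
\[
\dv\Nrd(T_0+T_1y)=\partial\dv H\in\partial z^A_2 .
\]
So the class of $y$ is zero by Lemma \ref{lemma_reciprocity}(1).

\emph{Step 2.} We reduce to a statement about norms. The group $\Sigma(D)$ contains $[D^*,D^*]$ (\cite[\S17]{KMRT}), which by Step 1 is the kernel of $\Nrd$. So it suffices to show that every $\lambda\in F^*\cap\Nrd(D^*)$ lies in $\Nrd\Sigma(D)$. If $\lambda=\Nrd d$, then $\lambda^2=\Nrd(\tau(d)d)$ and $\lambda^n=\Nrd\lambda$ lie in this group. This settles the case of odd $\ell$.

From now on $\ell=2$, so $p$ is odd. We use the notation of Section 2 with $A=D$. By diagonalization, $\Nrd\Sigma(D)=\cN(F)$. We must show that $\lambda\in\cN(F)$, and we are free to multiply $\lambda$ by elements of $\cN(F)$.

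\emph{Step 3.} We choose a fibration that has all the ramification in one fiber. Let $B_1\subset L$ be a smooth finitely generated $k$-algebra with fraction field $L$. After localizing, we may take $B_1$ to be $\tau$-stable and \'etale over $B_1^\tau$, and we may assume that $(D,\tau)$ extends to an Azumaya algebra with involution $\Lambda$ over $B_1$. Let $S$ be a model of $L$ containing $\Spec B_1$, and let $S^\circ$ be as in Lemma \ref{lemma_affine}. Choose a nonzero $t_1\in\cO(S^\circ)$ that vanishes on $S^\circ\setminus\Spec B_1$, and put $t=t_1\tau(t_1)$. Not all norms from $L$ are $p$-th powers, so after replacing $t_1$ by a multiple we have $t\notin F^p$.

Since $\tau\alpha=-\alpha$, the set of non-split valuations of $L$ is stable under $\tau$. Hence every non-split valuation ring $\cO$ contains $t_1$ and $\tau(t_1)$, and it follows that
\begin{equation}\label{eq_t}
t\in\fm_\cO\quad\text{or}\quad B_1\subset\cO .
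\end{equation}
In particular, $w(t)>0$ for every divisorial valuation $w$ at which $\alpha$ ramifies.

Let $C$ and $C_L$ be the regular projective curves over $k(t)$ with function fields $F$ and $L$. They are generically smooth, and $\alpha\in\Br(C_L)$. Let $C^\circ\subset C$ be the affine open subset of points whose local ring contains $B_1^\tau$. Then $\Lambda$ pulls back to $C^\circ$. A hat will denote base change from $k(t)$ to $k((t))$, which preserves regularity.

Call a closed point of $C$ or $\widehat C$ \emph{good} if $\alpha$ vanishes at the points of $C_L$, respectively $\widehat C_L$, above it. By \eqref{eq_t}, the points outside $C^\circ$ are good. A simple zero of the reduced norm of a hermitian matrix over $\Lambda$ is also good, because the order of a reduced norm is divisible by the local index.

We will use the following Bertini statement, for $Y=C^\circ$ or $Y=\widehat C^\circ$.
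\begin{itemize}
\item[(B)] Suppose we are given integral hermitian matrices of size $r$, with nonzero reduced norms, over the completions at finitely many closed points of $Y$. They can be approximated by a hermitian matrix over $\Lambda(Y)$ whose reduced norm has only simple zeros outside these points.
\end{itemize}
To see this, add the non-smooth points and a point of each component to the given set, and prescribe the identity matrix there. The hermitian matrices that satisfy the required congruences and have poles of bounded order at infinity form an affine space over an infinite field. If the bound is large, this space surjects onto first order jets at every other geometric point. Geometrically the reduced norm is the determinant of a general square matrix, so a double zero at a given point is a condition of codimension $2$. A general member therefore has the required property.

\emph{Step 4.} We arrange that all zeros and poles of $\lambda$ on $C$ are good. At each zero or pole $z\in C^\circ$, Corollary \ref{cor_local} gives a hermitian matrix $s_z$ over $F_z$ with $\Nrd s_z=\lambda$. We may take these of the same size. Let $\pi_z$ be a uniformizer, and take $N$ so large that the matrices $\pi_z^Ns_z$ are integral. By (B), choose $a$ close to $\pi_z^Ns_z$ and $b$ close to the scalar matrix $\pi_z^N$ at all these points. Replace $\lambda$ by $\lambda\Nrd b/\Nrd a$.

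\emph{Step 5.} We show that $\lambda\in\cN(\hF)$, where $\hF$ is the function field of any component of $\widehat C$. Let $\cO$ be a valuation ring of $F$ with $t\in\fm_\cO$. By Corollary \ref{cor_local} and approximation at its rank one coarsening, there is a hermitian matrix $s$ over $D$ with $\lambda/\Nrd s\in1+t\cO$. By compactness, there are finitely many such matrices and a model of $F$, fibered over $\bP^1$ by $t$, such that at every point $P$ over $t=0$ one of them satisfies $\lambda/\Nrd s\in1+t\cO_P$. We may assume that the reduced fiber has normal crossings.

Change base to $k[[t]]$, and choose the patches so that a single matrix works at all points of each $U$. Elements of $1+t\widehat R_P$ and of $1+t\widehat R_U$ are $n$-th powers. So there are hermitian matrices $s_P$ over $\hF_P$ and $s_U$ over $\hF_U$, of even size, with reduced norm $\lambda$.

Lemma \ref{lemma_hermitian} applies to each $\hF_\wp$ with its rank two valuation. It shows that $s_U-s_P\in\cV(\hF_\wp)$ is a combination of basic classes. A basic matrix is given by two hermitian matrices $h$ and $h\theta$ and two polynomials. These data can be approximated over $\hF_P$. If there is a second branch at $P$, we can at the same time approximate data with $a=b=1$ there, which give the zero class. The approximating matrices are basic, so their reduced norm is exactly $1$. They have the prescribed classes: if $s'=s(1+\varepsilon)$ with $\varepsilon$ small and $\Nrd s'=\Nrd s$, then $s'\approx s$ by means of $(1+\varepsilon)^{1/2}$.

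We add these matrices, or the negatives of their inverses, to $s_P$, and we add copies of $J$ to all $s_P$ and $s_U$. Then all the matrices have the same size $r$, and
\[
s_P=g_\wp^\dagger s_Ug_\wp,\qquad\Nrd g_\wp=1,
\]
at every branch. Apply (P1) to the Weil restriction of $\GL_r(D)$, and write $g_\wp=g_Ug_P^{-1}$. The matrices $g_P^\dagger s_Pg_P$ and $g_U^\dagger s_Ug_U$ glue to a hermitian matrix $s$ over $\hF$. The elements $\Nrd g_P$ and $\Nrd g_U$ glue to an element $c\in(L\otimes_F\hF)^*$, and $\Nrd s=\lambda c\tau(c)$. By (P2) and (P3), $c$ is a reduced norm from $D\otimes_F\hF$. Hence $c\tau(c)\in\cN(\hF)$, and so $\lambda\in\cN(\hF)$.

\emph{Step 6.} We write $\lambda=\Nrd a/(\Nrd b)^2$, where $a$ and $b$ are hermitian matrices over $\Lambda(\widehat C^\circ)$ whose reduced norms vanish only at good points. By Step 5, there is a hermitian matrix $s$ of some size $r\ge2$ over the ring of rational functions on $\widehat C$ with $\Nrd s=\lambda$.

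Let $z\in\widehat C^\circ$ be a pole of $s$ that is not good. Its residue field is a local field. Corestriction is injective on Brauer groups of local fields, so $z$ must split in $\widehat C_L$. The completed algebra at $z$ is therefore $B\times B^{\mathrm{op}}$, and $s$ corresponds to a matrix in $\GL_r(B)$. Its reduced norm is a unit by Step 4. By Hensel's lemma and the surjectivity of reduced norms over local fields, this unit is the reduced norm of a unit of the completed order. By Lemma \ref{lemma_local}, there is thus a product $g_z$ of elementary matrices such that $g_z^\dagger sg_z$ is integral.

Approximate the entries of these elementary matrices, at all such $z$ simultaneously, by elements that are regular elsewhere on $\widehat C^\circ$. We obtain a matrix $g$ with $\Nrd g=1$ such that $g^\dagger sg$ has only good poles, and we replace $s$ by $g^\dagger sg$. By (B), choose a hermitian $b$ that is close to a high power of a uniformizer at each remaining pole. Then $a=bsb$ is integral, and $a$ and $b$ are as required.

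\emph{Step 7.} We return from $k((t))$ to $k(t)$. In the Berkovich analytification of $\widehat C_L$, let $\Omega$ be the set of points over whose completed residue field $\alpha$ is nonzero. If $\alpha$ vanishes at a point, it vanishes in a neighborhood, since the local rings and their valued residue fields are henselian (\cite[\S2]{Berkovich}). So $\Omega$ is compact. It contains no point above a good point. Hence it lies over $\widehat C^\circ$, and $\Nrd a$ and $\Nrd b$ have no zeros on it.

A divisorial valuation $w$ of $L$ with $w(t)>0$ defines a point of the analytification, with completed residue field $L_w$, which is not a closed point of $\widehat C_L$. By Step 3, $\Omega$ contains the points defined by all ramified divisorial valuations. We add to $\Omega$ one more point defined by a divisorial valuation with $w(t)>0$.

The matrices $a$ and $b$ are $k((t))$-linear combinations of hermitian matrices over $\Lambda(C^\circ)$. Approximating the coefficients in $k(t)$, we obtain hermitian matrices $a'$ and $b'$ over $D$ with
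\[
|\Nrd a'/\Nrd a-1|<1,\qquad|\Nrd b'/\Nrd b-1|<1
\]
on $\Omega$. Put $\lambda'=\lambda(\Nrd b')^2/\Nrd a'\in F^*$. Then
\[
T_0+T_1\lambda'=1+T_1(\lambda'-1)
\]
is $\alpha$-unipotent. By Proposition \ref{prop_unipotent} and Lemma \ref{lemma_reciprocity}(2), we have $\lambda'\in\cN(F)$, and therefore $\lambda\in\cN(F)$.
\end{proof}

\begin{remark}
The finiteness of $k$ is essential in Lemmas \ref{lemma_affine} and \ref{lemma_descent}. The argument does not cover algebras of degree divisible by $p$, function fields of curves over number fields, or general fields of cohomological dimension $3$.
\end{remark}

\end{document}
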